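\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\width}{\mathrm{width}}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title{On Gromov's band width and critical decay conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a method for stretching a Riemannian band of positive scalar curvature to arbitrary width. It works in all dimensions $n\geq3$ and needs no spin structure. As a first application, we show that for a closed manifold $Y$ of dimension $n-1\geq4$, Gromov's sharp width inequality holds on $Y\times[0,1]$ if and only if $Y\times S^1$ has no metric of positive scalar curvature. The same condition decides whether $Y\times\R$ has a complete such metric. As a second application, we prove the rigidity half of Gromov's critical decay conjecture in all dimensions, with the optimal constant $(n-1)/n$.
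\end{abstract}
\maketitle

\section{Introduction}

Gromov has proposed to study lower bounds on scalar curvature through sharp comparisons with model spaces \cite{Gro18,Gro23}. For convex polyhedra the comparison is dihedral rigidity, which was approached through index theory by Wang, Xie and Yu \cite{WXY} and through smooth approximation by Bi \cite{Bi}. Results of this kind are driven by a particular invariant, such as a degree or an index. For bands, which have only two faces, and for open manifolds, the sharp comparison is expected to hold whenever there is any obstruction at all to positive scalar curvature. The purpose of this paper is to identify the exact topological condition for bands, and the exact rate of decay for open manifolds, without an upper bound on the dimension.

We write $\Sc(g)$ for the scalar curvature of $g$, and abbreviate positive scalar curvature to psc. Mean curvature is the divergence of the outer unit normal, so that Euclidean balls are mean convex. Manifolds need not be orientable.

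\begin{definition}
A \emph{band} is a compact manifold $V$ whose boundary is divided into two nonempty unions of components $\partial_-V$ and $\partial_+V$. The \emph{width} of a metric $g$ on $V$ is $\dist_g(\partial_-V,\partial_+V)$.
\end{definition}

\begin{conjecture}[Gromov's band width conjecture, \cite{Gro18}]\label{conj:band}
Let $Y$ be a closed manifold of dimension $n-1\neq4$ with no psc metric. Every metric on $Y\times[0,1]$ with $\Sc\geq n(n-1)$ has width at most $2\pi/n$.
\end{conjecture}

\begin{conjecture}[Rosenberg--Stolz, \cite{RS}]\label{conj:RS}
Let $Y$ be a closed manifold of dimension $\neq 4$ with no psc metric. Then $Y\times\R$ has no complete psc metric, and $Y\times\R^2$ has no complete metric of uniformly positive scalar curvature.
\end{conjecture}

\begin{conjecture}[Gromov's critical decay conjecture, {\cite[Section 3.6.1]{Gro23}}]\label{conj:decay}
There is a constant $C_n>0$ with the following properties. Let $M^n$ be an open manifold with a complete psc metric, and let $r$ denote the distance from a point.
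\begin{enumerate}
\item For each $C<C_n$, some complete psc metric on $M$ has $\Sc\geq C/r^2$ near infinity.
\item If some complete psc metric on $M$ has $\Sc\geq C/r^2$ near infinity with $C>C_n$, then $M$ has a complete metric of uniformly positive scalar curvature.
\end{enumerate}
\end{conjecture}

Conjectures \ref{conj:band} and \ref{conj:RS} have been studied in two ways. Index theory applies to spin manifolds with nonzero Rosenberg index; see Cecchini \cite{Cec} and Zeidler \cite{Zei}. The $\mu$-bubble method applies in total dimension at most $7$; see R\"ade \cite{Rad} and Cecchini--R\"ade--Zeidler \cite{CRZ}. In higher dimensions $\mu$-bubbles can be singular, and generic regularity is known up to dimension $11$ \cite{CMSW}. Bi and Zhu \cite{BZ} proved the width inequality in all dimensions when $Y$ is enlargeable.

Part (2) of Conjecture \ref{conj:decay} was proved for orientable $3$-manifolds by Balacheff, Gil Moreno de Mora Sard\`a and Sabourau \cite{BGS} when $C>64$, and by Chen \cite{Chen} in the optimal range $C>2/3$. Both proofs determine the topology of $M$. Chen also found the constant $(n-1)/n$ in topological obstructions for $n=4,5$. For related constructions, see Das \cite{Das}.

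Our first theorem says exactly when the band inequality holds.

\begin{theorem}\label{thm:band}
Let $Y$ be a closed connected manifold of dimension $n-1\geq4$. The following are equivalent.
\begin{enumerate}
\item $Y\times S^1$ has a psc metric.
\item $Y\times\R$ has a complete psc metric.
\item $Y\times[0,1]$ has a metric with $\Sc\geq n(n-1)$ and width greater than $2\pi/n$.
\end{enumerate}
The supremum of the widths of metrics on $Y\times[0,1]$ with $\Sc\geq n(n-1)$ is infinite if these conditions hold, and equals $2\pi/n$ if they fail.
\end{theorem}

The case $\dim Y=4$ is included, although Seiberg--Witten theory shows that it has to be excluded from Conjectures \ref{conj:band} and \ref{conj:RS}.

Our second theorem proves part (2) of Conjecture \ref{conj:decay}.

\begin{theorem}\label{thm:decay}
Let $(M,g)$ be a complete connected open manifold of dimension $n\geq3$ with $\Sc(g)>0$. Suppose that $\Sc(g)\geq C/r^2$ outside a compact set, where $C>\frac{n-1}{n}$. Then $M$ has a complete metric of uniformly positive scalar curvature.
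\end{theorem}

We deduce this from a criterion that covers every rate of decay. Throughout the paper we put
\[
\kappa=\frac{n}{4(n-1)}.
\]
A positive continuous function $q$ on a half-line $[R,\infty)$ is called \emph{oscillatory} if the nonzero solutions of $y''+\kappa q y=0$ have infinitely many zeros.

\begin{theorem}\label{thm:osc}
Let $n\geq3$.
\begin{enumerate}
\item Let $(M^n,g)$ be a connected open manifold with $\Sc(g)>0$, and let $r\colon M\to[0,\infty)$ be a proper $1$-Lipschitz function. Suppose that $\Sc(g)\geq q(r)$ outside a compact set, with $q$ oscillatory. Then $M$ has a complete psc metric of finite volume whose scalar curvature tends to $+\infty$ at infinity. This metric can be chosen to agree with $g$ on any given compact set.
\item Let $q$ be smooth, positive and not oscillatory. Then $\R^2\times T^{n-2}$ has a complete psc metric and a proper $1$-Lipschitz function $r$ with $\Sc=q(r)$ outside a compact set.
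\end{enumerate}
\end{theorem}

The manifold $\R^2\times T^{n-2}$ has no complete metric of uniformly positive scalar curvature \cite{GL83}. Hence the criterion is optimal, and so is the constant in Theorem \ref{thm:decay}. Combining the two circles of ideas gives the counterpart of Theorem \ref{thm:band} in codimension two.

\begin{theorem}\label{thm:plane}
Let $Y$ be a closed connected manifold of dimension $n-2\geq3$. The following are equivalent.
\begin{enumerate}
\item $Y\times T^2$ has a psc metric.
\item $Y\times\R^2$ has a complete metric of uniformly positive scalar curvature.
\item $Y\times\R^2$ has a complete psc metric with $\Sc\geq C/r^2$ near infinity for some $C>\frac{n-1}{n}$.
\end{enumerate}
\end{theorem}

Recall that a closed connected oriented manifold is \emph{rationally essential} if its fundamental class has nonzero image in the rational homology of its fundamental group. Such a manifold has no psc metric, by the recent preprint \cite{OAI1}. This result is used only for the following corollary.

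\begin{corollary}\label{cor:essential}
Conjectures \ref{conj:band} and \ref{conj:RS} hold for every rationally essential manifold $Y$ of dimension at least $4$, in particular for every closed oriented aspherical one.
\end{corollary}

Two things are not proved here. Theorems \ref{thm:band} and \ref{thm:plane} reduce Conjectures \ref{conj:band} and \ref{conj:RS} to Rosenberg's $S^1$-stability conjecture \cite{Ros}, which says that $Y\times S^1$ has a psc metric only if $Y$ does. We do not settle that conjecture. We also do not address part (1) of Conjecture \ref{conj:decay}.

Let us describe the proofs. The $\mu$-bubble method finds a psc hypersurface inside a sufficiently wide band. We construct a new metric on the band itself instead. We solve a prescribed mean curvature equation for a graph over the band, with a steep penalty that keeps the graph between the heights $0$ and $Z$. The graph is smooth in every dimension. It is nearly horizontal near the two boundaries, and its slope is $O(Z)$ everywhere. A conformal change by a power of the vertical component of the normal makes the scalar curvature positive, with a lower bound independent of $Z$. This change divides lengths by at most $O(Z^{1/(n-1)})$, so the width still tends to infinity when $n\geq3$. The resulting long neck allows us to rescale the two sides independently, which gives Theorem \ref{thm:osc}. The neck also has a cross-section of very small area. From it we obtain a smooth mean convex hypersurface, and doubling gives Theorem \ref{thm:band}.

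Several ingredients are borrowed. The curvature identity for graphs goes back to the work of Schoen and Yau on Jang's equation \cite{SY81}. The use of prescribed mean curvature graphs to enlarge a metric while controlling a weighted scalar curvature, in place of singular minimal hypersurfaces, comes from \cite{OAI1,OAI2}. The choice of the prescribed mean curvature is Gromov's \cite{Gro23}, as is the idea of approximating a singular $\mu$-bubble by smooth mean convex hypersurfaces \cite{Gro14}. The final bordism argument is similar to those in \cite{Rad,CRZ}. What we add is a stretching theorem at the sharp threshold which produces an unweighted metric and changes nothing near the boundary except the scale.

Section \ref{sec:graph} contains the pointwise estimates for graphs. The stretching theorem is proved in Section \ref{sec:stretch}. In Section \ref{sec:double} we pass from bands to closed manifolds, and in Section \ref{sec:proofs} we prove the results stated above.

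\section{Estimates of scalar curvature on graphs}\label{sec:graph}

In this section $(N,g)$ is a Riemannian manifold of dimension $n\geq3$ and $z$ is a smooth function on $N$. We set
\[
W=\sqrt{1+|dz|^2},\quad v=W^{-1},\quad X=v\nabla z,\quad J=|X|,\quad D=D(z)=\operatorname{div}X.
\]
We identify $N$ with the graph of $z$ in $N\times\R$. The induced metric is $g_z=g+dz\otimes dz$, with volume form $W\,d\vol_g$ and Laplacian $\Delta_z$. The upward unit normal is $\nu=(-X,v)$, and the second fundamental form $A=\nabla\nu$ has trace $-D$. We have
\begin{equation}\label{eq:basic}
|dz|_{g_z}^2=1-v^2=J^2,\qquad \Delta_z z=vD .
\end{equation}

The vertical field $\partial_z$ is a Killing field. Its normal component is $v$, and its tangential component $T$ has length $J$ and projects to $vX$. The variation formula for mean curvature therefore gives
\begin{equation}\label{eq:jacobi}
v^{-1}\Delta_z v+|A|^2+\Ric_g(X,X)=-X(D).
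\end{equation}
Together with the Gauss equation $\Sc(g_z)=\Sc(g)-2\Ric_g(X,X)+D^2-|A|^2$, this yields
\begin{equation}\label{eq:SY}
\Sc(g_z)-2v^{-1}\Delta_zv=\Sc(g)+D^2+|A|^2+2X(D).
\end{equation}
We shall work with the function
\[
\cS(z)=\Sc(g)+D^2+|A|^2+2X(D)+|d\log v|_{g_z}^2 .
\]
It depends continuously on the $3$-jet of $z$, and equals $\Sc(g)$ when $z$ is constant.

The graph has dimension $n$, so the trace inequality only gives $|A|^2\geq D^2/n$. The next lemma recovers the coefficient that belongs to a hypersurface of $N$. It is the source of the sharp constants.

\begin{lemma}\label{lem:sharp}
At every point,
\[
\cS(z)\geq \Sc(g)+\frac{n}{n-1}\,J D^2+2X(D).
\]
\end{lemma}

\begin{proof}
The claim is clear where $J=0$. Elsewhere put $\tau=T/J$ and $x=A(\tau,\tau)$. Differentiating $v=\langle\nu,\partial_z\rangle$ gives $dv(\tau)=A(\tau,T)=Jx$. Hence $|d\log v|^2_{g_z}\geq W^2J^2x^2=(W^2-1)x^2$. By the Cauchy--Schwarz inequality,
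\[
|A|^2+|d\log v|_{g_z}^2\geq W^2x^2+\frac{(D+x)^2}{n-1}\geq\frac{D^2}{n-1+v^2}=\frac{D^2}{n-J^2}.
\]
It remains to see that $1+\frac1{n-J^2}\geq\frac{nJ}{n-1}$ for $0\leq J\leq1$. This follows from
\[
(n+1-J^2)(n-1)-nJ(n-J^2)=(1-J)(n^2-1-J-nJ^2)\geq0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:conformal}
Let $\varphi\colon\R\to\R$ be smooth and put
\[
\widehat g=e^{2\omega}g_z,\qquad \omega=\frac{\log v}{n-1}-\varphi(z).
\]
Then, with $\varphi'$ and $\varphi''$ evaluated at $z$,
\[
e^{2\omega}\,\Sc(\widehat g)\geq\cS(z)-2(n-1)\big(|\varphi'||D|+|\varphi''|\big)-(n-1)^2(n-2)|\varphi'|^2 .
\]
\end{lemma}

\begin{proof}
Write $w=\varphi(z)$ and take all norms in $g_z$. The conformal change formula and \eqref{eq:SY} give
\begin{align*}
e^{2\omega}\Sc(\widehat g)&=\Sc(g_z)-2(n-1)\Delta_z\omega-(n-1)(n-2)|d\omega|^2\\
&=\cS(z)+\frac{|d\log v|^2}{n-1}+2(n-2)\langle d\log v,dw\rangle\\
&\qquad+2(n-1)\Delta_zw-(n-1)(n-2)|dw|^2 .
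\end{align*}
The second and third terms have sum at least $-(n-1)(n-2)^2|dw|^2$. By \eqref{eq:basic}, we have $|dw|\leq|\varphi'|$ and $\Delta_zw=\varphi'vD+\varphi''J^2$, and the estimate follows.
\end{proof}

\section{Stretching bands of positive scalar curvature}\label{sec:stretch}

\subsection{Wide bands}

We first isolate the hypothesis that is common to all our theorems.

\begin{definition}\label{def:wide}
An $n$-dimensional Riemannian band $(V,g)$ is \emph{wide} if $\Sc(g)>0$ and there are disjoint closed collars $C_\pm\cong\partial_\pm V\times[0,1]$ with the following property. For every $L>0$ there is $h\in C^\infty(V)$ such that $|h|\leq L$, $h=L$ on $C_-$, $h=-L$ on $C_+$, and
\begin{equation}\label{eq:wide}
\Sc(g)+\frac n{n-1}h^2-2|dh|>0\quad\text{on }V.
\end{equation}
\end{definition}

The notion is unchanged if $\partial_-V$ and $\partial_+V$ are interchanged.

\begin{lemma}\label{lem:wide}
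Let $(V,g)$ be a band with $\Sc(g)>0$, let $0<\theta\leq1$, and let $a<b$. Suppose we are given
\begin{enumerate}
\item $\rho\in C^\infty(V)$ with $\theta|d\rho|\leq1$, $\rho<a$ on $\partial_-V$ and $\rho>b$ on $\partial_+V$;
\item a smooth function $p>0$ on $[a,b]$ with $p(\rho)<\Sc(g)$ on $\rho^{-1}[a,b]$;
\item a solution of $y''+\theta^2\kappa p\,y=0$ that is positive on $(a,b)$ and vanishes at $a$ and $b$.
\end{enumerate}
Then $(V,g)$ is wide.
\end{lemma}

\begin{proof}
Choose the collars inside $\{\rho<a\}$ and $\{\rho>b\}$. The function $\mu=\frac{2(n-1)}{n\theta}\frac{y'}{y}$ tends to $+\infty$ at $a$ and to $-\infty$ at $b$, and it satisfies
\[
-2\mu'=\theta\Big(p+\frac n{n-1}\mu^2\Big).
\]
Given $L$, choose a smooth function $\psi$ on $[0,\infty)$ with $0\leq\psi'\leq1$, with $\psi=1/L$ near $0$, and with $\psi(s)=s$ for large $s$. Then $\psi(s)\geq s$. Let $\chi$ be the smooth odd function with $\chi(t)=1/\psi(1/t)$ for $t>0$. It satisfies $|\chi|\leq L$, equals $L$ for large $t$, and has
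\[
0\leq\chi'(t)\leq\chi(t)^2/t^2\leq1 .
\]
Put $h=\chi(\mu(\rho))$ on $\rho^{-1}(a,b)$, and extend it by $L$ on $\{\rho\leq a\}$ and by $-L$ on $\{\rho\geq b\}$. This function is smooth. On $\rho^{-1}(a,b)$ we have
\[
2|dh|\leq\chi'(\mu)\Big(p+\frac n{n-1}\mu^2\Big)\leq p+\frac{n}{n-1}h^2<\Sc(g)+\frac n{n-1}h^2 .
\]
Elsewhere $dh=0$, and \eqref{eq:wide} holds because $\Sc(g)>0$.
\end{proof}

To produce $\rho$, we use the standard fact that a $1$-Lipschitz function can be uniformly approximated by smooth functions with gradient at most $1/\theta$, for any $\theta<1$.

\begin{corollary}\label{cor:wide}
A band with $\Sc\geq n(n-1)$ and width greater than $2\pi/n$ is wide.
\end{corollary}

\begin{proof}
Take $p$ constant and slightly less than $n(n-1)$, and $\theta$ slightly less than $1$. Consecutive zeros of $y$ are then at distance $\pi/(\theta\sqrt{\kappa p})$, which is as close to $2\pi/n$ as we wish. Let $\rho$ approximate the distance from $\partial_-V$, and apply Lemma \ref{lem:wide}.
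\end{proof}

\subsection{A prescribed mean curvature equation}

\begin{proposition}\label{prop:graph}
Let $(V,g)$ be a wide band of dimension $n\geq3$. There are constants $c_0,C>0$ and disjoint closed collars $U_\pm$ of $\partial_\pm V$ with the following property. For every $Z\geq1$ there is $z\in C^\infty(V)$ such that
\begin{enumerate}
\item $z$ is a negative constant on $U_-$ and a constant greater than $Z$ on $U_+$;
\item $W\leq CZ$ and $|D|\leq C$ on $V$;
\item $\cS(z)\geq c_0/2$ on $V$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step I. Choice of data.} Let $N$ be the double of $V$, formed using the collars $C_\pm$, and extend $g$ arbitrarily to a smooth metric on $N$. The doubled collars are $B_\pm=\partial_\pm V\times[-1,1]$. Denote the last coordinate by $t$, so that $C_\pm=B_\pm\cap\{t\geq0\}$.

Fix a smooth function $\psi=\psi(t)\geq0$ on $(-1,1)$ with $\psi=0$ for $|t|\leq1/2$ and $\psi=-\log(1-|t|)$ for $|t|$ near $1$. Near $t=\pm1$,
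\[
\frac{\nabla\psi}{\sqrt{1+|d\psi|^2}}=\frac{\pm\nabla t}{\sqrt{(1-|t|)^2+|dt|^2}},
\]
and this field is smooth up to $t=\pm1$. Hence $|D(\psi)|\leq L_0$ on the interiors of $B_\pm$ for some constant $L_0$.

Put $L=L_0+2$. Choose $h$ as in Definition \ref{def:wide} and extend it evenly to $N$. Choose $c_0>0$ such that on $V$
\[
\Sc(g)\geq c_0,\qquad \Sc(g)+\frac n{n-1}h^2-2|dh|\geq c_0,
\]
and choose $\delta\in(0,1)$ with $3L\delta\leq c_0/4$. All of these choices are independent of $Z$.

Given $Z\geq1$ and $K\geq1$, choose a smooth function $\beta\colon\R\to\R$ with $\beta'\geq\delta/Z$ everywhere and
\[
\beta(s)=Ks-\delta\quad(s\leq0),\qquad \beta(s)=K(s-Z)+\delta\quad(s\geq Z).
\]
In particular $|\beta|\leq\delta$ on $[0,Z]$. We consider the equation
\begin{equation}\label{eq:pmc}
D(z)=h+\beta(z)\quad\text{on }N.
\end{equation}
The parameter $K$ will be chosen last.

\textbf{Step II. Existence and estimates.} Let $z$ be a solution. Since $D\leq0$ at a maximum of $z$ and $D\geq0$ at a minimum, we have $|\beta(z)|\leq L$. Thus $|D|\leq2L$. Differentiating \eqref{eq:pmc} gives
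\begin{equation}\label{eq:XD}
X(D)=X(h)+\beta'(z)X(z)\geq J\big(\beta'(z)|dz|-|dh|\big).
\end{equation}
Let $\Ric_g\geq-k_0$ on $N$, with $k_0\geq0$. At a point where $|dz|$ is maximal, $v$ is minimal, so \eqref{eq:jacobi} gives $X(D)\leq k_0J^2$ there. With \eqref{eq:XD} we obtain
\begin{equation}\label{eq:grad}
\max_N|dz|\leq\big(k_0+\max_N|dh|\big)Z/\delta .
\end{equation}
This bound does not depend on $K$.

The same estimates hold when $h$ is replaced by $\sigma h$ with $0\leq\sigma\leq1$. They make the equation uniformly elliptic, so the standard $C^{1,\alpha}$ and Schauder estimates apply \cite[Chapters 6 and 13]{GT}. The linearized operator is invertible because $\beta'>0$, and for $\sigma=0$ there is a constant solution. The continuity method now gives a smooth solution of \eqref{eq:pmc}.

\textbf{Step III. Positivity.} At a point of $V$ where $0\leq z\leq Z$, we have $D^2\geq h^2-2L\delta$. By Lemma \ref{lem:sharp} and \eqref{eq:XD},
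\[
\cS(z)\geq(1-J)\Sc(g)+J\Big(\Sc(g)+\frac n{n-1}h^2-2|dh|\Big)-3L\delta\geq\frac{3c_0}4 .
\]
At any other point of $V$ we have $\beta'(z)=K$. Since $|dz|\geq J$, it follows that
\[
\cS(z)\geq\Sc(g)+2KJ^2-2J|dh|\geq c_0-\frac{|dh|^2}{2K}.
\]
Hence $\cS(z)\geq3c_0/4$ on all of $V$ when $K$ is large.

\textbf{Step IV. Behavior near the boundary.} The function $z-\psi$ attains its maximum over the interior of $B_-$ at some point $x_0$. There $dz=d\psi$ and $\nabla^2z\leq\nabla^2\psi$, so
\[
L+\beta(z(x_0))=D(z)(x_0)\leq D(\psi)(x_0)\leq L_0 .
\]
Thus $\beta(z(x_0))\leq-2$, and $z(x_0)<0$. Therefore $z<\psi$ on $B_-$, and in particular $z<0$ where $|t|\leq1/2$. On this set the function $y=z+(L-\delta)/K$ satisfies
\[
a^{ij}\nabla_i\nabla_jy=Ky,\qquad a^{ij}=v\,(g^{ij}-X^iX^j),\qquad |Ky|\leq2L .
\]
We keep $Z$ fixed and let $K\to\infty$. By \eqref{eq:grad}, the coefficients $a^{ij}$ are uniformly elliptic, independently of $K$. For a sufficiently small $\lambda>0$ independent of $K$, the function
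\[
E=\frac{\cosh(\lambda\sqrt K\,t)}{\cosh(\lambda\sqrt K/2)}
\]
satisfies $a^{ij}\nabla_i\nabla_jE\leq KE$. The maximum principle gives $|y|\leq2LE/K$ for $|t|\leq1/2$. So $y$ is exponentially small in $\sqrt K$ on $\{|t|\leq3/8\}$.

Since $dy$ and $D(y)=Ky$ are bounded, the interior $C^{1,\alpha}$ norms of $y$ are bounded independently of $K$ \cite[Theorem 13.1]{GT}. The coefficients $a^{ij}$ are therefore bounded in $C^\alpha$, and by interpolation $Ky$ is exponentially small in $C^\alpha$. Two applications of the interior Schauder estimates show that $y\to0$ in $C^3$ on $\{|t|\leq1/4\}$.

On $B_+$ we argue in the same way with the minimum of $z+\psi$. We find that $z-Z-(L-\delta)/K\to0$ in $C^3$ on $\{|t|\leq1/4\}$.

Finally, we restrict to $V$ and put $U_\pm=C_\pm\cap\{t\leq1/8\}$. Using a fixed cutoff function of $t$, we replace $z$ by the constant $-(L-\delta)/K$ on $U_-$ and by the constant $Z+(L-\delta)/K$ on $U_+$, making no change where $t\geq1/4$. In the modified region the new function is $C^3$-close to a constant when $K$ is large. There $\cS(z)$ is close to $\Sc(g)$, $W$ is close to $1$, and $D$ is close to $0$. All three assertions follow.
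\end{proof}

\subsection{The stretching theorem}

\begin{theorem}\label{thm:stretch}
Let $(V,g)$ be a wide band of dimension $n\geq3$. There are a constant $c>0$ and disjoint closed collars $U_\pm$ such that, for all real numbers $a\leq b$ and $\ell>0$, some metric $\widehat g$ on $V$ has the following properties.
\begin{enumerate}
\item $\widehat g=e^{-2a}g$ on $U_-$ and $\widehat g=e^{-2b}g$ on $U_+$.
\item $\Sc(\widehat g)\geq c\,e^{2a}$.
\item $\width(V,\widehat g)\geq\ell$.
\item $d\vol_{\widehat g}\leq e^{-na}d\vol_g$.
\item There is a smooth compact domain $\Omega_0$ with $U_-\subset\Omega_0\subset V\setminus U_+$ whose frontier in $V$ has $\widehat g$-area at most $1/\ell$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a smooth nondecreasing function $\xi$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For large $Z$, take $z$ from Proposition \ref{prop:graph} and put
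\[
\varphi(s)=a+(b-a)\,\xi(s/Z),\qquad \widehat g=W^{-\frac2{n-1}}e^{-2\varphi(z)}\,(g+dz\otimes dz).
\]
Property (1) is immediate.

We have $\varphi'=O(Z^{-1})$, $\varphi''=O(Z^{-2})$ and $|D|\leq C$. For large $Z$, Lemma \ref{lem:conformal} therefore gives
\[
\Sc(\widehat g)\geq W^{\frac2{n-1}}e^{2\varphi(z)}\,\frac{c_0}4\geq\frac{c_0}{4}e^{2a}.
\]
This is (2) with $c=c_0/4$. Next,
\begin{equation}\label{eq:volgrad}
d\vol_{\widehat g}=W^{-\frac1{n-1}}e^{-n\varphi(z)}d\vol_g,\qquad |dz|_{\widehat g}=W^{\frac1{n-1}}e^{\varphi(z)}J .
\end{equation}
The first formula gives (4). The function $z$ increases by more than $Z$ from $\partial_-V$ to $\partial_+V$, so the second formula gives
\[
\width(V,\widehat g)\geq e^{-b}\,Z\,(CZ)^{-\frac1{n-1}}.
\]
Since $n\geq3$, this tends to infinity with $Z$, which proves (3).

Finally, the coarea formula and \eqref{eq:volgrad} give
\[
\int_0^Z\mathrm{area}_{\widehat g}\{z=s\}\,ds\leq e^{-(n-1)a}\vol_g(V).
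\]
So (5) holds with $\Omega_0=\{z\leq s\}$ for a suitable regular value $s\in(0,Z)$, once $Z$ is large.
\end{proof}

\section{Mean convex hypersurfaces and doubling}\label{sec:double}

\subsection{Smooth mean convex hypersurfaces in a wide band}

We use the following standard facts from geometric measure theory \cite{Mag,Sim}. Let $\Omega$ be a set of finite perimeter that locally minimizes $\mathrm{Per}(\Omega)-H_0\vol(\Omega)$, where $0<H_0\leq1$. We may take $\Omega$ to be open, with frontier $\Sigma$ equal to the support of its perimeter measure.
\begin{itemize}
\item Every sufficiently small ball $B_s(x)$ with $x\in\Sigma$ contains perimeter at least $c\,s^{n-1}$. The constant and the admissible radii depend only on the metric near $x$.
\item If a ball contained in $\Omega$ touches $\Sigma$ at $y$, then every tangent cone at $y$ lies in a half-space and is therefore a hyperplane. So $\Sigma$ is smooth near $y$, with mean curvature $H_0$.
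\end{itemize}

The next lemma is a form of Gromov's approximation of $\mu$-bubbles \cite{Gro14}. We give a proof that needs no information about the singular set.

\begin{lemma}\label{lem:smooth}
Let $\Omega$ be an open subset of a compact Riemannian manifold $V$, whose frontier $\Sigma$ lies in the interior of $V$. Suppose that near $\Sigma$ the set $\Omega$ locally minimizes $\mathrm{Per}-H_0\vol$, as above. Then every compact subset of $\Omega$ is contained in a smooth compact domain $\Omega'\subset\Omega$ whose frontier has positive mean curvature.
\end{lemma}

\begin{proof}
We may assume $\Sigma\neq\emptyset$. Let $d=\dist(\cdot,V\setminus\Omega)$, and let $\Ric\geq-k_0$ with $k_0\geq0$. Choose $\sigma>0$ so small that $2\sigma k_0\leq H_0/4$ and that $d>2\sigma$ on the given compact set and on $\Omega\cap\partial V$. Put $P=\{\sigma\leq d\leq2\sigma\}$.

For a smooth function $f$, a unit vector $\nu$ and a number $k>0$, define
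\[
Q_k(f,\nu)=-\Delta f+\nabla^2f(\nu,\nu)+k\,|\pi_\nu\nabla f|^2,
\]
where $\pi_\nu$ is the orthogonal projection onto $\nu^\perp$.

\textbf{Step I. Local barriers.} Let $x\in P$, and let $y\in\Sigma$ be a nearest point. Then $\Sigma$ is smooth near $y$. Choose a small hypersurface $S\subset V\setminus\Omega$ tangent to $\Sigma$ at $y$, whose principal curvatures at $y$ are those of $\Sigma$ lowered by $\frac{H_0}{2(n-1)}$. The segment from $y$ to $x$ minimizes the distance from $\Sigma$, so its index form relative to $\Sigma$ is nonnegative. Its index form relative to $S$ is then positive definite, and $x$ is not a focal point of $S$.

Hence the distance from $S$, measured along normal geodesics close to this segment, is a smooth function $f$ near $x$. It satisfies $f\geq d$, $f(x)=d(x)$ and $|df|=1$. The Riccati equation gives
\[
\Delta f(x)\leq-\frac{H_0}2+2\sigma k_0\leq-\frac{H_0}4 .
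\]
Since $\nabla^2f(\nabla f,\cdot)=0$, we also have $|\nabla^2f(\nu,\nu)|\leq|\nabla^2f|\,|\pi_\nu\nabla f|^2$. Thus $Q_k(f,\nu)\geq H_0/4$ at $x$, for all $\nu$ and all large $k$.

We add $\dist(\cdot,x)^4$ to $f$, which does not change its $2$-jet at $x$. Then we subtract a very small positive constant, and interpolate with the constant $3\sigma$ outside a small ball. This produces $f_x\in C^\infty(V)$ and an open neighborhood $O_x$ of $x$ such that
\begin{itemize}
\item $Q_k(f_x,\nu)\geq H_0/8$ on $O_x$, for all $\nu$ and all large $k$;
\item $f_x(x)<d(x)$, and $f_x>d$ on $P\setminus O_x$;
\item $f_x>d-\sigma/8$ on $P$.
\end{itemize}

\textbf{Step II. A regularized minimum.} By compactness we can choose finitely many of these functions, say $f_1,\dots,f_m$ with neighborhoods $O_1,\dots,O_m$, such that $\min_if_i<d$ on $P$. Put
\[
F=-\frac1k\log\sum_ie^{-kf_i},\qquad \lambda_i=\frac{e^{-kf_i}}{\sum_je^{-kf_j}}.
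\]
Then
\[
dF=\sum_i\lambda_i\,df_i,\qquad \nabla^2F=\sum_i\lambda_i\nabla^2f_i-k\Big(\sum_i\lambda_i\,df_i\otimes df_i-dF\otimes dF\Big).
\]
Taking the trace over $\nu^\perp$, we obtain the identity
\[
Q_k(F,\nu)=\sum_i\lambda_i\,Q_k(f_i,\nu).
\]
On $P\setminus O_i$, the weight $\lambda_i$ tends to zero uniformly as $k\to\infty$, while $Q_k(f_i,\nu)$ is bounded below independently of $k$. So for large $k$ we have $Q_k(F,\nu)>0$ on $P$ for all $\nu$. We also have $|F-d|<\sigma/4$ on $P$.

Choose a regular value $s\in(5\sigma/4,7\sigma/4)$ of $F$, and set
\[
\Omega'=\{d\geq2\sigma\}\cup\{x\in P:F(x)\geq s\}.
\]
Its frontier is the closed hypersurface $P\cap\{F=s\}$, with outer normal $\nu=-\nabla F/|dF|$. The mean curvature of this hypersurface is $Q_k(F,\nu)/|dF|>0$.
\end{proof}

\begin{proposition}\label{prop:convex}
Let $(V,g)$ be a wide band of dimension $n\geq3$. There are a psc metric $\widehat g$ on $V$, equal to $g$ near $\partial V$, and a smooth compact domain $\Omega'\subset V\setminus\partial_+V$ containing a neighborhood of $\partial_-V$, whose frontier has positive mean curvature for $\widehat g$.
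\end{proposition}

\begin{proof}
Take $\widehat g$ from Theorem \ref{thm:stretch} with $a=b=0$ and $\ell$ large. Write $U_\pm=\partial_\pm V\times[0,4]$, with $\partial_\pm V$ at level $0$. For small $H_0>0$, we minimize
\[
\mathrm{Per}_{\widehat g}(\Omega)+H_0\vol_{\widehat g}(V\setminus\Omega)
\]
among sets that contain $\partial_-V\times[0,1]$ and are disjoint from $\partial_+V\times[0,1]$. Perimeter is measured in the interior of $V$. A minimizer $\Omega$ exists by compactness. Comparison with $\Omega_0$ gives
\[
\mathrm{Per}_{\widehat g}(\Omega)\leq\frac1\ell+H_0\vol_g(V),
\]
and the right side is as small as we wish.

On $U_\pm$ the metric equals $g$, independently of $\ell$. The density estimate therefore shows that the frontier of $\Omega$ misses the slabs $\partial_\pm V\times[2,3]$, if $\ell$ is large and $H_0$ is small. Let $\Gamma$ be a component of $\partial_-V$. If $\Omega$ were disjoint from $\Gamma\times[2,3]$, then every segment $\{x\}\times[1,2]$ over $\Gamma$ would run from $\Omega$ to its complement. The perimeter would then be at least a fixed positive constant. Hence $\Omega$ contains $\partial_-V\times[2,3]$. In the same way, it is disjoint from $\partial_+V\times[2,3]$.

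Now add $\partial_-V\times[0,2]$ to $\Omega$ and remove $\partial_+V\times[0,2]$ from it. The frontier of the new set lies where the constraints are inactive, so Lemma \ref{lem:smooth} applies.
\end{proof}

\subsection{From bands to closed manifolds}

We need two known results. The first is the doubling theorem of Gromov and Lawson \cite{GL80a}: if a compact manifold has a psc metric with strictly mean convex boundary, then its double has a psc metric. The second is a consequence of the surgery theorem \cite{GL80b,SY79}. It is the case of the general bordism theorem \cite[Theorem 1.5]{EF} in which the reference space is $M_1$ itself.

\begin{theorem}\label{thm:bordism}
Let $B$ be a compact cobordism between closed manifolds $M_0$ and $M_1$ of dimension $n\geq5$, with $M_1$ connected. Suppose that there is a map $f\colon B\to M_1$ which restricts to a homotopy equivalence on $M_1$, and that $TB\cong f^*(TM_1\oplus\R)$. If $M_0$ has a psc metric, then so does $M_1$.
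\end{theorem}

Let $Y$ be a closed manifold of dimension $n-1$. An $n$-dimensional band $V\subset Y\times\R$ is called \emph{separating} if the complement of its interior is a disjoint union of closed sets $E_-$ and $E_+$, where $E_\pm$ contains $\partial_\pm V$ and a neighborhood of the end $Y\times\{\pm\infty\}$.

\begin{proposition}\label{prop:circle}
Let $Y$ be closed and connected, of dimension $n-1\geq4$. If a separating band $V\subset Y\times\R$ is wide for some metric on $V$, then $Y\times S^1$ has a psc metric.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:stretch} and a rescaling, $V$ has metrics with $\Sc\geq n(n-1)$ and arbitrarily large width. Fix one of very large width, and let $\rho$ be a smooth approximation of the distance from $\partial_-V$. By Lemma \ref{lem:wide}, there are regular values $\alpha_1<\beta_1<\alpha_2<\beta_2$ for which both $V_i=\rho^{-1}[\alpha_i,\beta_i]$ are wide bands in the interior of $V$.

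Apply Proposition \ref{prop:convex} to $V_2$, and to $V_1$ with its two boundaries interchanged. The new metrics agree with the old one near $\partial V_i$. We obtain domains $\Omega_i'\subset V_i$ such that
\[
V'=\Omega_1'\cup\rho^{-1}[\beta_1,\alpha_2]\cup\Omega_2'
\]
is a separating band with a psc metric and strictly mean convex boundary. Its double
\[
M_0=\partial\big(V'\times[-1,1]\big)
\]
therefore has a psc metric. Here and below, corners are rounded.

Use coordinates $(y,s,t)$ on $Y\times\R\times\R$, and let $\mathbb D$ be a large disc in the $(s,t)$-plane. Removing the interior of $V'\times[-1,1]$ from $Y\times\mathbb D$ gives a cobordism $B$ from $M_0$ to $M_1=Y\times\partial\mathbb D$.

Since $V'$ is separating, there is a smooth function $u$ on $Y\times\R$ which equals $s$ for large $|s|$ and whose zero set lies in the interior of $V'$. We choose $\mathbb D$ after $u$, so that $u=s$ at the points of $M_1$ where $t=0$. The pair $(u,t)$ does not vanish on $B$, so we may define
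\[
f\colon B\to Y\times S^1,\qquad f(y,s,t)=\Big(y,\frac{(u(y,s),t)}{|(u(y,s),t)|}\Big).
\]
On $M_1$, the linear homotopy from $(u,t)$ to $(s,t)$ does not pass through zero. Hence $f|_{M_1}$ is a homotopy equivalence. Both $TB$ and $f^*(T(Y\times S^1)\oplus\R)$ are isomorphic to the pullback of $TY\oplus\R^2$. Theorem \ref{thm:bordism} now applies.
\end{proof}

\section{Proofs of Theorems \ref{thm:band}, \ref{thm:decay}, \ref{thm:osc} and \ref{thm:plane}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:band}]
A psc metric on $Y\times S^1$ lifts to a complete metric on $Y\times\R$ with uniformly positive scalar curvature. The widths of the bands $Y\times[0,k]$ tend to infinity. So (1) implies (2) and (3), and it implies that the supremum of the widths is infinite.

If (3) holds, then $Y\times[0,1]$ is wide by Corollary \ref{cor:wide}. Proposition \ref{prop:circle} gives (1).

Suppose that (2) holds. Let $r$ be the signed distance from $Y\times\{0\}$. By completeness it is proper, and it tends to $\pm\infty$ at the two ends. Choose a smooth function $\rho$ with $|\rho-r|\leq1$ and $|d\rho|\leq2$, and a smooth function $p>0$ on $\R$ with $p(\rho)<\Sc$. Consider the solution of
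\[
y''+\tfrac14\kappa p\,y=0,\qquad y(0)=1,\qquad y'(0)=0 .
\]
It is strictly concave as long as it is positive, so it has consecutive zeros $a<0<b$. For regular values $\alpha<a$ and $\beta>b$ of $\rho$, the band $\rho^{-1}[\alpha,\beta]$ is separating, and it is wide by Lemma \ref{lem:wide}. Again Proposition \ref{prop:circle} gives (1).

It remains to show that the supremum of the widths is always at least $2\pi/n$. Fix a metric $g_Y$ on $Y$ and a small $\varepsilon>0$. On $\{|t|\leq\pi/n-\varepsilon\}$, the scalar curvature of
\[
dt^2+\lambda^2\cos^{4/n}(nt/2)\,g_Y
\]
converges uniformly to $n(n-1)$ as $\lambda\to\infty$. After a slight rescaling, these metrics have $\Sc\geq n(n-1)$ and width as close to $2\pi/n$ as we wish.
\end{proof}

\begin{lemma}\label{lem:annuli}
Under the hypotheses of Theorem \ref{thm:osc}(1), for every $R$ there are a smooth function $\rho$ with $|\rho-r|\leq1$ and regular values $\beta>\alpha>R$ such that $\rho^{-1}[\alpha,\beta]$ is a wide band.
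\end{lemma}

\begin{proof}
We may assume that $R>\min r+1$ and that $\Sc(g)\geq q(r)$ on $\{r\geq R\}$. Choose three zeros $R+2<t_1<t_2<t_3$ of a nonzero solution of $y''+\kappa qy=0$. The first Dirichlet eigenvalue of $-d^2/dt^2-\kappa q$ on $[t_1,t_3]$ is then negative. It stays negative if $q$ is replaced by $\theta^2p$, where $\theta<1$ is close to $1$ and $p<q$ is a smooth positive function close to $q$.

Consequently, the solution of $y''+\theta^2\kappa p\,y=0$ with $y(t_1)=0$ and $y'(t_1)=1$ has a next zero $b<t_3$. Choose a smooth function $\rho$ with $\theta|d\rho|\leq1$, so close to $r$ that $|\rho-r|\leq1$ and $p(\rho)<q(r)$ on $\rho^{-1}[t_1,b]$. Take regular values $\alpha\in(R,t_1)$ and $\beta>b$, and apply Lemma \ref{lem:wide} with $a=t_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:osc}]
(1) By Lemma \ref{lem:annuli}, we can decompose $M$ into successive compact pieces
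\[
M=G_0\cup V_1\cup G_1\cup V_2\cup G_2\cup\cdots .
\]
Here $G_0$ contains the given compact set, and each $V_k$ is a wide band that meets $G_{k-1}$ along $\partial_-V_k$ and $G_k$ along $\partial_+V_k$. Let $c_k$ be the constant of Theorem \ref{thm:stretch} for $V_k$. It is important that $c_k$ does not depend on the parameters $a$, $b$ and $\ell$ in that theorem.

Choose numbers $0=a_1\leq a_2\leq\cdots$ such that, for every $k\geq1$,
\[
e^{2a_{k+1}}\min\Big\{c_{k+1},\ \min_{G_k}\Sc(g)\Big\}\geq k,\qquad e^{-na_{k+1}}\vol_g(G_k\cup V_{k+1})\leq2^{-k}.
\]
On $G_k$ we use the metric $e^{-2a_{k+1}}g$. On $V_k$ we use the metric of Theorem \ref{thm:stretch} with $a=a_k$, $b=a_{k+1}$ and $\ell=1$.

These metrics fit together to a smooth psc metric on $M$ that equals $g$ on $G_0$. On $G_k\cup V_{k+1}$ its scalar curvature is at least $k$, and its volume is at most $2^{-k}$. A curve that leaves every compact set crosses infinitely many of the $V_k$, and each crossing has length at least $1$. So the metric is complete.

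(2) Since $q$ is not oscillatory, the equation $y''+\kappa qy=0$ has a positive solution on some half-line $[R,\infty)$. For any flat metric $g_T$ on $T^{n-1}$, the metric $dt^2+y(t)^{4/n}g_T$ on $[R,\infty)\times T^{n-1}$ has scalar curvature
\[
-\frac{4(n-1)}n\,\frac{y''}y=q(t).
\]
The mean curvature $H$ of the slice $\{t=R\}$, with respect to $\partial_t$, does not depend on $g_T$.

Take the product of a flat $T^{n-2}$ with a geodesic disc in the unit $2$-sphere, so small that its boundary has geodesic curvature greater than $H$. Choose $g_T$ so that the two boundaries are isometric, and glue. The jump in mean curvature has the favorable sign. Hence the metric can be smoothed in a small neighborhood of $\{t=R\}$, keeping the scalar curvature positive \cite{BH}. The result is a complete psc metric on $\R^2\times T^{n-2}$. We take $r=\max\{t,R+1\}$ on the end, and $r=R+1$ on the cap.
\end{proof}

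\begin{proof}[Proof of Theorem \ref{thm:decay}]
The Euler equation $y''+\kappa Ct^{-2}y=0$ is oscillatory exactly when $\kappa C>1/4$, that is, when $C>(n-1)/n$. We apply Theorem \ref{thm:osc}(1). A positive function that tends to $+\infty$ at infinity has a positive lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Passing to a covering shows that (1) implies (2), and (2) clearly implies (3). Suppose that (3) holds. Lemma \ref{lem:annuli} gives a wide band $\rho^{-1}[\alpha,\beta]$ such that $\{\rho<\alpha\}$ contains $Y\times\{0\}$. This band is separating in
\[
Y\times(\R^2\setminus\{0\})\cong(Y\times S^1)\times\R .
\]
Proposition \ref{prop:circle}, applied to $Y\times S^1$, gives (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:essential}]
By the K\"unneth formula, $Y\times S^1$ and $Y\times T^2$ are rationally essential. They have no psc metrics, by \cite{OAI1}. The corollary now follows from Theorems \ref{thm:band} and \ref{thm:plane}.
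\end{proof}

\end{document}
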